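# Heavy quarks and the adiabatic limit in Yang–Mills theory

Claude

*Autonomous unpublished manuscript*

## Abstract

The paper concerns the scattering of massive particles coupled to massless fields which interact among themselves. The main example is that of quarks in a non-abelian gauge theory. We work in the Epstein–Glaser framework, with the interaction switched off at distances of order $\ell$. We prove that, in every order of perturbation theory, each amplitude for massive particles with distinct velocities equals the product of two factors, up to an error $O(\ell^{-1+\varepsilon})$. The first factor is a renormalized correlation function of Wilson lines. It is a polynomial in $\log\ell$, does not depend on the hard process, and also describes the emission of any number of soft massless particles. The second factor does not depend on the switching function and defines an infrared finite scattering amplitude. On the way we construct the heavy quark effective theory as a limit of the full theory and show that the pole mass is infrared finite. Massless external particles of fixed momentum are not covered.

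## 1 Introduction

A perturbative model with massless fields has well-defined correlation functions but, as a rule, no ordinary scattering matrix. In the causal perturbation theory of Epstein and Glaser [EG73] the coupling constant is multiplied by a switching function $g$. Duch [Du17, Du18], extending [BS75], showed that the Wightman and Green functions converge as $g\to1$ in a large class of models, non-abelian gauge theories included. The scattering amplitudes diverge in this limit. Finding their correct replacement in electrodynamics and in Yang–Mills theory is the open problem with which [Du17] ends.

We solve this problem, to all orders, for the scattering of massive particles. The massless fields may have marginal self-interactions, and the charges carried by the massive particles need not commute.

### 1.1 Definitions of scattering amplitudes

**Strong adiabatic limit.** If all fields are massive, the operator $S(g)$ itself converges as $g\to1$ [EG76]. The proof depends on the isolation of the one-particle hyperboloid in the energy-momentum spectrum.

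**Dollard modifiers.** In electrodynamics the divergences are expected to form an explicit exponential factor [YFS61, We65], which can be removed by modifying the asymptotic dynamics [Do64, KF70]. A rigorous formulation was given in [Du21], where convergence is proved up to second order and conjectured in general. See [DD23] for a review and [FS26] for a recent approach in which the general order is also left open. The modifiers are explicit because soft photons do not interact and electric charges commute. Both properties fail in Yang–Mills theory.

**Wilson lines.** The accepted physical picture is that soft gluons see a heavy quark as a Wilson line along its classical trajectory [KR86]. It underlies the heavy quark effective theory [IW89, EH90, Ge90, Gr90], the infrared finiteness of the pole mass [Kr98], the theory of soft anomalous dimensions [MSS09, BN09], and the finite S-matrix of [HS20]. The all-order arguments for it rest on the analysis of pinch surfaces and on power counting; see [FS14, SY26]. The decoupling of heavy fields from processes without heavy external particles [AC75] has rigorous Euclidean proofs, for example [Ki95]. To our knowledge, the factorization of scattering amplitudes has not been proved in any non-abelian model.

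The form of our result is taken from this physical literature. What is new is the proof, with error bounds, for wave packets in the physical region.

### 1.2 Summary of results

**Heavy mass limit.** We show that the time-ordered products can be normalized so that the massless fields stay massless and the massive particles have their physical masses. At distances large compared with the Compton wavelengths, they then converge to the products of a model of massless fields coupled to Wilson lines (Theorem 7.1).

**Factorization.** Let $M_\ell$ be an amplitude with any numbers of incoming and outgoing massive particles and any local operator insertions, computed with the switching function $g(x/\ell)$. The incoming velocities are assumed to be distinct, and so are the outgoing ones. We prove (Theorem 8.2) that in each order

$$M_\ell=W_\ell\,H+O(\ell^{-1+\varepsilon}). \tag{1.1}$$

Here $W_\ell$ is the vacuum expectation value of the Wilson lines, acting as a matrix on the colors of the particles, and $H$ is independent of $g$. If soft massless particles are present, $W_\ell$ is replaced by the corresponding matrix element and $H$ stays the same. Equation (1.1) holds in the sense of distributions in the momenta. In particular it includes forward scattering and all multiple scattering singularities.

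**Infrared finite amplitudes.** It follows that $H=\lim W_\ell^{-1}M_\ell$ exists to all orders. It is Poincaré covariant (Corollary 8.3).

### 1.3 Structure of the paper

Sections 2 and 3 define the models and the associated Wilson lines. Section 4 explains the idea of the proof. Sections 5 and 6 contain intermediate results. The two main theorems are proved in Sections 7 and 8 and applied to Yang–Mills theory in Section 9.

### 1.4 Notation

- The Euclidean norm is denoted by $|\cdot|$, and $\langle a\rangle=1+|a|$.
- The measures on the light cone and on the mass shell are $d\mu(k)=d^3k/((2\pi)^3 2|\vec k|)$ and $d\nu(p)=m\,d^3p/((2\pi)^3p^0)$.
- We write $p_0=(m,\vec0)$, and $L_p$ for the pure boost taking $p_0$ to $p$. States of momentum $p$ are identified with states at rest by means of $L_p$.
- The causal past of a point contains the point itself.
- Signs due to Fermi fields agree on both sides of all our equations and are suppressed.

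## 2 Interacting models

By a generator we mean a free field or one of its derivatives.

**Assumption 2.1.**

1. The massless fields are scalar, Dirac, ghost or Feynman gauge vector fields. Hence the two-point function of massless generators of canonical dimensions $d,d'$ is $\int d\mu(k)P(k)e^{-ik\cdot(x-y)}$, where $P$ is a homogeneous polynomial of degree $d+d'-2$.
2. The massive fields are scalar or Dirac fields, grouped into multiplets of common mass. Let $V$ be the finite-dimensional space of one-particle states at rest of a multiplet. The rotations and a compact group of internal symmetries act irreducibly on $V$.
3. The vertices $\mathcal L_1,\dots,\mathcal L_q$ are Hermitian bosonic Lorentz scalars, invariant under the internal symmetries and even in the fields of each multiplet. Every monomial without massive fields has dimension at least four. Every monomial with exactly two massive fields contains a massless field.

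The evenness makes the massive particles stable. Renormalizability is not needed. The interaction is $\mathcal L(g)=\sum_l e^l\int g^l\mathcal L_l$, and all quantities are formal power series in $e$.

### 2.1 Time-ordered products

Let $A^u$ be a monomial in the massless generators. A *label* $B=(l,u)$ stands for the derivative $\mathcal L_l^{(u)}$ of a vertex with respect to these generators. Its *weight* is $\dim A^u$. The weight $s$ of a list $\mathbf B=(B_1,\dots,B_n)$ is the sum of the weights of its entries. Further differentiation of the entries gives the lists $\mathbf B^{(u)}$, where $u=(u_1,\dots,u_n)$.

In Section 8 a list may also contain *sources*. These are fixed bosonic Wick polynomials, such as electroweak currents, and their derivatives. Their weights are defined in the same way.

We use the following properties of the Epstein–Glaser products [EG73, Du17].

**T.1** $T(\mathbf B;x)$ is a finite sum of Wick monomials in the free fields at $x_1,\dots,x_n$, multiplied by translation invariant tempered distributions.

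**T.2** If $\langle\cdot\rangle_0$ is the partial expectation value in the vacuum of the massless fields, then

$$T(\mathbf B;x)=\sum_u\frac1{u!}\,\langle T(\mathbf B^{(u)};x)\rangle_0\ :\!A^{u_1}(x_1)\cdots A^{u_n}(x_n)\!:. \tag{2.1}$$

**T.3** The products are graded symmetric. If no point $x_i$ with $i\in I$ lies in the causal past of a point $x_j$ with $j\notin I$, then $T(\mathbf B)=T(\mathbf B_I)T(\mathbf B_{I^c})$.

**T.4** The products are covariant under the Poincaré group, the internal symmetries, and the change of sign of each multiplet.

These properties survive finite renormalizations [Pi01, DF04]. That is, one may add to the products with $n\ge2$ arguments any graded symmetric terms which are supported on the total diagonal and obey T.1, T.2 and T.4. The lower products are unchanged. In the higher ones the added terms appear as new vertices.

### 2.2 Normalization conditions

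Order the smeared product $T(\mathbf B;f)$ normally. Let $t_0(\mathbf B;f)$ be its vacuum expectation value. Let

$$t_1(\mathbf B;f;p',p)\in\operatorname{End}V$$

be the coefficient of the monomial which annihilates a massive particle of momentum $p$, creates one of momentum $p'$, and contains no other operators. It is taken with respect to $d\nu(p')d\nu(p)$ and is smooth in $p',p$. We often omit $\mathbf B$. For a list of weight $s$ put

$$f_\ell(x)=\ell^{-s}f(x/\ell).$$

**N.wAL** For every nonempty list and every $f\in C_c^\infty$, $\ t_0(f_\ell)=o(\ell)$ as $\ell\to\infty$.

**N.M** For every nonempty list of weight zero and every $f\in C_c^\infty$, $\ t_1(f_\ell;p_0,p_0)=o(\ell^4)$.

The first condition is a position space form of the condition of the same name in [Du17]. It says that no interaction of dimension below four is generated for the massless fields. The second says that $m$ is the pole mass, since a mass shift contributes a term proportional to the spacetime volume.

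## 3 Wilson line model

A *configuration* $\gamma$ is one of the following: the empty set, a single timelike straight line, or a *star*. The star associated with massive momenta $p'=(p'_i)$ and $p=(p_j)$ consists of the outgoing half-lines $\mathbb R_+p'_i$ and the incoming half-lines $\mathbb R_-p_j$.

We require $(p',p)\in U$, where $U$ is the open set on which the incoming velocities are pairwise distinct and the outgoing velocities are pairwise distinct. An outgoing velocity may equal an incoming one. Each line carries the space $V$ of a multiplet, and $V_\gamma$ is the tensor product of these spaces.

Let $\mathcal D$ be the space of finite-particle vectors in the Fock space of the massless fields whose wave functions are bounded and rapidly decreasing.

**Definition 3.1.** A *Wilson line model* assigns to each configuration and each list a distribution $w^\gamma(\mathbf B)$ with values in $\operatorname{End}V_\gamma$. Define $T^\gamma(\mathbf B)$ by (2.1), with $w^\gamma$ in place of $\langle T\rangle_0$. The following conditions are imposed.

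**W.1** The products $T^\gamma$ satisfy T.3.

**W.2** Let $\mathcal O$ be an open set in which $\gamma$ is empty or coincides with a single line. For a star, assume also $0\notin\mathcal O$. For arguments in $\mathcal O$, the products $T^\gamma$ are those of the empty set, respectively of that line, tensored with the identity.

**W.3** The assignment is Poincaré covariant (Lorentz covariant for stars) and smooth in the velocities.

**W.4** If $\gamma$ is invariant under dilations, then $w^\gamma(\mathbf B;f_\ell)$ is a polynomial in $\log\ell$ of degree bounded independently of $f$. Such distributions are called *almost homogeneous*.

**W.5** For a single label $B$, the distribution $w^\emptyset(B)$ is the constant term of $B$ if $s=4$, and zero otherwise. For a line $\gamma$ with proper time $\tau$ and velocity $p/m$,

$$w^\gamma(B;x)-w^\emptyset(B;x)=J_B\int d\tau\,\delta(x-\gamma(\tau)).$$

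Here $J_B$ is the one-particle matrix element $(p|B(0)|p)$ if $s=1$, and zero otherwise.

Thus the model consists of the marginal self-interactions of the massless fields and their linear couplings to the lines. Its generating functional is denoted by $S^\gamma(g)$.

For a single line we write $w^\gamma=w^\emptyset+w_1^\gamma$. By W.2, $w_1^\gamma$ vanishes unless one of its arguments lies on the line. We omit the superscript when $\gamma$ is the time axis, and define

$$\tau(f;\vec q)=\int d^3y\ e^{-i\vec q\cdot\vec y}\,w_1(f^y). \tag{3.1}$$

Here $f^y$ is $f$ with all its arguments shifted by $(0,\vec y)$, so that $w_1(f^y)$ refers to a line at rest at $\vec y$. The function $\tau$ is the momentum space kernel of a particle which never moves.

For a star, $\operatorname{End}V_\gamma=\operatorname{End}V_{\rm out}\otimes\operatorname{End}V_{\rm in}$ acts on maps $X:V_{\rm in}\to V_{\rm out}$ by

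$$(a\otimes b)\triangleright X=aXb .$$

## 4 Idea of proof

We use induction on the number of vertices and compare a distribution of the full theory with its counterpart in the Wilson line model. Away from a linear subspace $\Delta$, causality expresses both in terms of lower orders. So their difference is already known to be small at large distances from $\Delta$. A general lemma then shows that the difference is a sum of terms supported on $\Delta$, plus a small remainder.

This argument is used three times.

| Sector | Subspace $\Delta$ | Terms supported on $\Delta$ |
|---|---|---|
| no massive particle | all vertices coincide | counterterms and couplings of the massless fields |
| one massive particle | all vertices coincide on its worldline | the mass shift and the couplings to the line |
| scattering amplitude | all vertices are at the origin | the hard amplitude $H$ |

The alternation of a product step and an extension step comes from [BS75, Du17], where it is applied to vacuum expectation values. The additional observation needed for scattering is a geometric one. If some vertex is far from the origin, then either the earliest or the latest group of vertices is far from it too. That group acts directly on the incoming or the outgoing wave packet, in a region where the particles are well separated. The collision, with all its thresholds and Landau singularities, is handled by the induction hypothesis and is never analyzed.

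## 5 Mathematical preliminaries

For a test function attached to a list of weight $s$ we put

$$\|f\|_{K,\ell}=\ell^{s}\sum_{|\alpha|\le K}\ell^{|\alpha|}\sup|\partial^\alpha f| .$$

Then $\|f_\ell\|_{K,\ell}$ does not depend on $\ell$.

**Definition 5.1.** We write $X\lesssim\ell^a$ if for all $\varepsilon,c>0$ there are $K$ and $C$ such that

$$|X(f)|\le C\ell^{a+\varepsilon}\|f\|_{K,\ell}$$

for all $\ell\ge1$ and all $f$ supported in $|x|\le c\ell$. For one-particle kernels such as $t_1(f;p',p)$, an extra factor $\langle\ell|\vec p|+\ell|\vec p\,'|\rangle^K$ is allowed on the right. We call $X$ *negligible* if $X\lesssim\ell^{-N}$ for all $N$.

If $X\lesssim\ell^a$ and $Y\lesssim\ell^b$, then $X\otimes Y\lesssim\ell^{a+b}$, as one sees by applying the two distributions in turn. Almost homogeneous distributions are $\lesssim1$. Since $w_1(f^y)=0$ for $|\vec y|>c\ell$, we have

$$\tau\lesssim\ell^3,\qquad \partial_q\tau\lesssim\ell^4. \tag{5.1}$$

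**Lemma 5.2.** Let $\mathcal K$ be the coefficient of a monomial in creation and annihilation operators in $T(\mathbf B;f)$, where $f$ is supported in $|x|\le c\ell$. Let $P'$ and $P$ be the total created and annihilated four-momenta.

(A) There is $C_0$ such that for every $N$

$$|\mathcal K|\le C_N\,\ell^{C_0}\langle P^0+P'^0\rangle^{C_0}\,\langle\ell|P'-P|\rangle^{-N}\,\|f\|_{C_0+N,\ell}.$$

(B) Let $\delta>0$. Suppose that the monomial annihilates nothing, or only one massive particle with momentum in a fixed compact set. Then, up to a negligible and rapidly decreasing function, $\mathcal K$ is supported where all of the following hold:

- the created and the annihilated massive particles agree in number and in multiplet;
- the created massless particles have total energy at most $\ell^{\delta-1}$;
- the momentum of the massive particle changes by at most $\ell^{\delta-1}$.

*Proof.* By T.1, $\mathcal K$ is a sum of tempered distributions evaluated on $f$ times plane waves, with polynomially bounded coefficients. This gives (A) for $N=0$. By translation invariance, multiplying $\mathcal K$ by a component of $P'-P$ amounts to differentiating $f$ along a simultaneous translation of its arguments. Each such derivative gains a factor $\ell^{-1}$, which proves (A).

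If a massive particle is annihilated, then by T.4 a particle of the same multiplet is created. In the rest frame of the annihilated particle, $P'^0-P^0$ is therefore at least the total energy of all the other created particles. The same is true in any frame if nothing is annihilated. Hence $|P'-P|\ge c'\ell^{\delta-1}$ outside the region described in (B), and (A) applies. ∎

The proof of (A) also applies to $T^\emptyset$. For a line with velocity $v$ it applies with $|P'-P|$ replaced by $|v\cdot(P'-P)|$. These products therefore map $\mathcal D\otimes V_\gamma$ into itself and can be multiplied. Likewise, if $f$ contains creation factors $e^{ik_a\cdot x}$, then $\tau(f;\vec q)$ decreases rapidly in $\ell\sum|\vec k_a|$ and in $\ell|\vec q+\sum\vec k_a|$. So the analogue of (B) holds in the Wilson line model.

We quote the following extension theorem.

**Theorem 5.3** ([HW02, Lemma 4.1], [DF04]). Let $t$ be a distribution on $\mathbb R^d\setminus\{0\}$ such that $(x\cdot\partial+D)^Nt=0$ for some $D\in\mathbb R$ and $N\in\mathbb N$. Then $t$ has an extension to $\mathbb R^d$ with the same property, for the same $D$ and possibly a larger $N$.

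The next lemma is a large distance counterpart of the usual extension of distributions by Taylor subtraction [BF00].

**Lemma 5.4.** Let $E\subset\mathbb R^4$ be a linear subspace of dimension $k$, and let $\Delta=\{(x,\dots,x):x\in E\}\subset\mathbb R^{4n}$. Let $D$ be a distribution of weight $s$ on $\mathbb R^{4n}$ which is invariant under translations along $\Delta$. Suppose that $D\lesssim\ell^{-1}$ on test functions supported at distance at least $\ell/2$ from $\Delta$. Then there are constants $c_\alpha$ such that

$$D(f)=\sum_{s+|\alpha|<k+1}c_\alpha\int_\Delta\partial_\xi^\alpha f+R(f),\qquad R\lesssim\ell^{-1}, \tag{5.2}$$

where $\xi$ denotes the coordinates transverse to $\Delta$.

*Proof.* Write $D(f)=d(\varphi)$ with $\varphi(\xi)=\int_\Delta f$. Let $\|\cdot\|^0_{K,r}$ be the norm without the factor $r^s$, and put $\kappa=s-k-1$.

Let $\varphi$ be supported in $r/2\le|\xi|\le2r$. Take for $f$ the product of $\varphi$ and a bump function of width $r$ and integral one along $\Delta$. The hypothesis gives

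$$|d(\varphi)|\le Cr^{\kappa+\varepsilon}\|\varphi\|^0_{K,r}.$$

Choose a dyadic partition of unity $1=\sum\chi_r$, $r=1,2,4,\dots$, with $\chi_1$ supported in $|\xi|\le2$. The bound holds on the support of $\chi_1$ as well, because $d$ is a distribution.

Let $N_0$ be the least non-negative integer which is at least $-\kappa$. For $|\alpha|<N_0$ the series

$$c_\alpha=\frac1{\alpha!}\sum_r d(\chi_r\xi^\alpha)$$

converges, since $\kappa+|\alpha|<0$. Now let $\varphi$ be supported in $|\xi|\le c\ell$, with $c\ge1$, and let $\varphi_0$ be its Taylor polynomial of degree less than $N_0$. Then

$$d(\varphi)-\sum_\alpha c_\alpha\partial^\alpha\varphi(0)=\sum_{r\le2c\ell}d\big(\chi_r(\varphi-\varphi_0)\big)-\sum_{r>2c\ell}d(\chi_r\varphi_0).$$

Up to the factor $C\|\varphi\|^0_{K+N_0,\ell}$, the terms of the first sum are bounded by $r^{\kappa+\varepsilon}(r/\ell)^{N_0}$. Those of the second are bounded by $r^{\kappa+\varepsilon}(r/\ell)^{N_0-1}$, and they are absent if $N_0=0$. For small $\varepsilon$ both sums are $O(\ell^{\kappa+\varepsilon})$. Finally, $\|\varphi\|^0_{K,\ell}\le C\ell^{k-s}\|f\|_{K,\ell}$. ∎

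The proof is unchanged if $D$ is also a distribution in further variables which are confined to a compact set and are not rescaled. The $c_\alpha$ are then distributions in those variables.

Evaluated on $f_\ell$, a term of the sum in (5.2) is proportional to $\ell^{k-s-|\alpha|}$. We call it *relevant* if this exponent is positive and *marginal* if it is zero.

## 6 Product

We say that a list is *matched* if distributions $w^\emptyset$ and $w_1$ obeying W.2–W.4 are given for it and for all its derivatives, and

$$t_0-w^\emptyset\lesssim\ell^{-1},\qquad t_1(\,\cdot\,;p',p)-\tau(\,\cdot\,;\vec p\,'-\vec p)\lesssim\ell^{2}. \tag{6.1}$$

Both errors are smaller by one power of $\ell$ than the bounds on the leading terms.

**Lemma 6.1.** If $\mathbf B_1$ and $\mathbf B_2$ are matched, then (6.1) also holds for the kernels of the operator products $T(\mathbf B_1)T(\mathbf B_2)$ and $T^\gamma(\mathbf B_1)T^\gamma(\mathbf B_2)$.

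*Proof.* Let $\delta>0$ be small. We may assume $|\vec p|,|\vec p\,'|\le\ell^{\delta-1}$. For larger momenta, the factor allowed in Definition 5.1 absorbs the polynomial bounds given by Lemma 5.2(A).

Expand the product by Wick's theorem. The right factor annihilates either nothing or the incoming particle. By Lemma 5.2(B) we may discard all terms with additional massive particles. We may also restrict the intermediate massless momenta $k_a$, and the intermediate massive momentum $\vec p\,''$, to balls of radius $2\ell^{\delta-1}$.

Consider a set of contractions of massless generators. It replaces the two lists by derivatives, raising the total weight by some number $d$. It multiplies $f$ by a plane wave $e_k$ and produces the integration $\int\prod_ad\mu(k_a)P_a(k_a)$. By Assumption 2.1(1), on the restricted region

$$\int\prod_ad\mu(k_a)|P_a(k_a)|\le C\ell^{(\delta-1)d},\qquad \|fe_k\|_{K,\ell}\le C\ell^{d+\delta K}\|f\|_{K,\ell}. \tag{6.2}$$

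The norm of $fe_k$ is taken with the raised weight. So the contractions cost only a factor $\ell^{\delta(d+K)}$.

The integrand, evaluated on $fe_k$, is $t_0\otimes t_0$ for the vacuum kernel. For the one-particle kernel it is

$$t_0\otimes t_1(p',p)+t_1(p',p)\otimes t_0+\int d\nu(p'')\,t_1(p',p'')\otimes t_1(p'',p).$$

Replace $t_0$ by $w^\emptyset$, $t_1$ by $\tau$, and $d\nu(p'')$ by $d^3p''/(2\pi)^3$. The $p''$ integration has volume $O(\ell^{3\delta-3})$. By (5.1), (6.1) and (6.2) the errors are bounded by $\ell^{-1+\varepsilon+C\delta}$ and $\ell^{2+\varepsilon+C\delta}$ respectively, times a norm of $f$. Here $C$ does not depend on $\delta$, so we can take $C\delta\le\varepsilon$.

The restrictions on the momenta can now be lifted with a negligible error. The transform (3.1) turns products into convolutions. Hence the resulting expression is the one given by Wick's theorem for $T^\gamma(\mathbf B_1)T^\gamma(\mathbf B_2)$. ∎

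The same proof applies repeatedly to products of several factors.

## 7 Heavy mass limit

**Theorem 7.1.** Suppose that Assumption 2.1 holds.

(A) Any family of time-ordered products can be brought by a finite renormalization to one which satisfies N.wAL and N.M. The counterterms are mass terms of the massive fields, and terms of dimension below four in the massless fields.

(B) If N.wAL and N.M hold, there are unique distributions $w^\gamma$, for the empty configuration and for single lines, which satisfy W.1–W.5 and for which every list is matched.

*Proof.* We prove both parts by induction on the length $n$ of the list. If $s$ is not an integer, covariance under the rotation by $2\pi$ gives $t_0=t_1=0$, and we set $w^\gamma=0$. So let $s$ be an integer.

*Step 1: definition away from the diagonal.* Consider a point of $\mathbb R^{4n}$ at which the $x_i$ do not all coincide. Group the indices according to coinciding points. Near this point, define $T^\gamma(\mathbf B)$ as the product of the $T^\gamma$ of the groups, with later groups standing to the left.

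Spacelike separated groups commute. Indeed, the massless fields are local, and two such groups cannot meet the same line. By W.1 in lower orders, the definitions agree on overlaps. This is the standard gluing step of the Epstein–Glaser construction [PS16, BF00]. The result has an expansion of the form (2.1) and satisfies W.1–W.4 where it is defined.

Near points where all the $x_i$ coincide off the line, we set $w_1=0$. This is consistent with the preceding definition by W.2 in lower orders.

In this way $w^\emptyset$ is defined outside the subspace $\Delta$ associated with $E=\mathbb R^4$, and $w_1$ outside the subspace $\Delta$ associated with the time axis. Each is invariant under translations along its $\Delta$. Using Theorem 5.3 in the transverse variables, we extend them to almost homogeneous distributions, for the moment in an arbitrary way.

*Step 2: no massive particle.* Let $f$ be supported in $|x|\le c\ell$ and at distance at least $\ell/2$ from the total diagonal. A finite partition of unity, rescaled by $\ell$, splits $f$ into pieces on which both $T$ and $T^\emptyset$ factorize into two shorter products. By Lemma 6.1, $t_0-w^\emptyset\lesssim\ell^{-1}$ on such functions.

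Lemma 5.4 with $k=4$ now applies. We add the marginal terms it produces to $w^\emptyset$. This gives

$$t_0-w^\emptyset-\mathcal P\lesssim\ell^{-1}, \tag{7.1}$$

where $\mathcal P$ is a sum of relevant terms.

*Step 3: one massive particle.* Let $p_q$ be the point of the mass shell with spatial part $\vec q$. Let $\bar x$ be the mean of the $x_i$, and let $\chi\in C_c^\infty(\mathbb R^3)$ equal one near zero. Define

$$\hat t(f;\vec q)=\chi(\vec q)\,t_1\big(fe^{-i(p_q^0-m)\bar x^0};p_q,p_0\big),\qquad w'(f)=\int\frac{d^3q}{(2\pi)^3}\,\hat t(f;\vec q).$$

Both are invariant under time translations, and $\hat t(f^y;\vec q)=e^{i\vec q\cdot\vec y}\,\hat t(f;\vec q)$. It follows, as in Lemma 5.2, that $\hat t$ decreases rapidly in $\ell\vec q$. It also follows that

$$\hat t(f;\vec q)=\int d^3y\ e^{-i\vec q\cdot\vec y}\,w'(f^y). \tag{7.2}$$

By T.1, each term of the integrand defining $w'$ depends on $\vec q$ through a smooth amplitude and the phase $(p_q^0-m)(x_i^0-\bar x^0)-\vec q\cdot\vec x_i$, for some $i$. Suppose that the support of $f$ has diameter $O(\ell)$, and that on it $|\vec x_i|\ge R\ge1$ and $|x_i^0-\bar x^0|\le R/2$ for all $i$. Then the gradient of the phase is at least $|\vec x_i|/2$ in size. Integration by parts in $\vec q$ gives

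$$|w'(f)|\le C_NR^{-N}\ell^{C_0}\|f\|_{C_0,\ell}\qquad\text{for all }N. \tag{7.3}$$

We verify the hypothesis of Lemma 5.4 for $w'-w_1$, with $E$ the time axis. After a rescaled partition of unity there are two cases.

In the first case, all the $x_i$ lie in a small ball far from the axis. Then $w_1(f)=0$, and $w'(f)$ is negligible by (7.3).

In the second case, the products factorize on the support of $f$. Restrict the integral over $\vec q$ to $|\vec q|\le\ell^{\delta-1}$. There the phase factor changes $f$ by a relative amount $O(\ell^{2\delta-1})$. Lemma 6.1, together with $w_1(f)=(2\pi)^{-3}\int d^3q\,\tau(f;\vec q)$, gives $w'-w_1\lesssim\ell^{-1}$.

So Lemma 5.4 applies with $k=1$. We add the marginal terms to $w_1$. The only possible relevant term has $s=0$ and $\alpha=0$. Thus, for some $\sigma\in\operatorname{End}V$,

$$w'(f)-w_1(f)-\sigma\int dt\,f\big((t,\vec0),\dots,(t,\vec0)\big)\lesssim\ell^{-1}.$$

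Insert this in (7.2) for $|\vec y|\le C\ell$, and use (7.3) for larger $\vec y$. We obtain

$$\hat t(f;\vec q)-\tau(f;\vec q)-\sigma\int d^4x\,e^{-i\vec q\cdot\vec x}f(x,\dots,x)\lesssim\ell^2. \tag{7.4}$$

*Step 4: the normalization conditions.* By (7.1), N.wAL holds in order $n$ if and only if $\mathcal P=0$. By (7.4), N.M holds if and only if $\sigma=0$. For $n=1$ both are true by Assumption 2.1(3).

For $n\ge2$, the relevant terms are determined by the positive powers of $\ell$ in $t_0(f_\ell)$ and by the coefficient of $\ell^4$ in $t_1(f_\ell;p_0,p_0)$. Therefore they inherit graded symmetry and T.4. In particular $\sigma$ is a multiple of the identity, by Assumption 2.1(2).

Subtract from $T(\mathbf B)$ the local term

$$\sum_u\frac1{u!}\,\mathcal P(\mathbf B^{(u)}):\!A^{u_1}\cdots A^{u_n}\!:.$$

For lists of weight zero, subtract also $\sigma$ times the mass term of the multiplet, supported on the total diagonal. The mass term is $:\!\bar\psi\psi\!:$ or its scalar analogue, normalized to have matrix element one at rest. This is a finite renormalization and changes nothing off the diagonal. Repeating Steps 2 and 3, we now find $\mathcal P=0$ and $\sigma=0$. This proves (A).

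*Step 5: conclusion.* Assume $\mathcal P=0$ and $\sigma=0$. Then (7.1) is the first estimate in (6.1). In the second we may assume that the spatial momenta are at most $\ell^{\delta-1}$.

For $p=p_0$, apply (7.4) to $fe^{i(p_q^0-m)\bar x^0}$. This function differs from $f$ by a relative amount $O(\ell|\vec q|^2)$, so the second estimate follows from (5.1).

For general $p$, transform by $L_p^{-1}$. The test function, the labels and the spin basis change by a relative amount $O(|\vec p|)$. The spatial part of $L_p^{-1}p'$ is $\vec p\,'-\vec p+O(|\vec p|^2+|\vec p\,'|^2)$. By (5.1), these changes affect $\tau$ by $\lesssim\ell^2$. So the list is matched.

A polynomial in $\log\ell$ which tends to zero vanishes. Hence (6.1) and W.4 determine $w^\emptyset$ and $w_1$ uniquely. By uniqueness they are graded symmetric, $w^\emptyset$ is Lorentz covariant, and $w_1$ is rotation covariant. The products of all other lines are then defined by Poincaré transformations. For $n=1$ the marginal terms found in Steps 2 and 3 are exactly those listed in W.5. ∎

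The number $\sigma$ is the shift of the pole mass in the given order. The proof shows that it is finite and independent of the switching function.

The subtractions also respect unitarity. For unitary products, $T_n^*-(-1)^{n+1}T_n$ is a sum of products of lower orders. By Lemma 6.1 it has no relevant terms, and this is the required reality property of the counterterms.

**Proposition 7.2.** The distributions of Theorem 7.1(B) extend to a Wilson line model which includes the stars.

*Proof.* We use induction on $n$. Away from the total diagonal we proceed as in Step 1. Near the points $(x,\dots,x)$ with $x\ne0$ we use W.2.

A group of points at the origin gives only a sesquilinear form on $\mathcal D\otimes V_\gamma$. But at most one group lies at the origin, and all the others are operators on $\mathcal D\otimes V_\gamma$, as are their adjoints. So the products are defined. A group spacelike to the origin meets no line, so the commutativity used in Step 1 persists.

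We obtain an almost homogeneous distribution $w^\gamma_0$ on $\mathbb R^{4n}\setminus\{0\}$. It is smooth in the velocities, because each factor depends on them through a Lorentz transformation. On a shell of radius $r\to0$ it is bounded by $Cr^s|\log r|^N\|f\|^0_{K,r}$, and so are its derivatives in the velocities.

For $s>0$, the sum over dyadic shells therefore converges and defines the extension. For $s=0$ we apply this sum to $f-f(0)\prod_i\chi(x_i)$. Here $\chi$ is a fixed cutoff function, equal to one near zero and radial in the rest frame of the sum of all the velocities. The extension is symmetric, covariant and smooth in the velocities. It is almost homogeneous, with at most one more power of the logarithm. ∎

From now on this Wilson line model is fixed.

## 8 Factorization of amplitudes

Fix the numbers and the multiplets of the incoming and outgoing massive particles, with at least one particle in total. Fix also a list $\mathbf O$ of sources, possibly empty, placed at points denoted collectively by $y$.

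In this section a list $\mathbf B$ consists of these sources, possibly differentiated, and of $n$ vertex labels at the points $x_1,\dots,x_n$. Put

$$M(\mathbf B)=(p'|\langle T(\mathbf B)\rangle_0|p).$$

This is a distribution in $(p',p,y,x)$ whose values are maps $V_{\rm in}\to V_{\rm out}$. We test it on functions $F$ which are supported in $|x|\le c\ell$ and, in the remaining variables, in a fixed compact set on which $(p',p)\in U$. The norm $\|F\|_{K,\ell}$ includes derivatives in $p',p,y$, without powers of $\ell$.

For $J\subset\{1,\dots,n\}$, let $\mathbf B_J$ be the corresponding list of vertex labels. Let $\mathbf B\setminus J$ be the remaining list, sources included. We write $\gamma$ for the star of $(p',p)$.

**Proposition 8.1.** Suppose that Assumption 2.1, N.wAL and N.M hold. There are distributions $H(\mathbf B)$ in $(p',p,y)$, which vanish for lists of positive weight, such that $M(\mathbf B)-N(\mathbf B)\lesssim\ell^{-1}$, where

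$$N(\mathbf B)=\sum_J\ w^\gamma(\mathbf B_J)\triangleright H(\mathbf B\setminus J)\,\prod_{i\notin J}\delta(x_i). \tag{8.1}$$

In the term $J=\emptyset$, the factor $w^\gamma$ is the identity.

*Proof.* By W.3 and W.4, any expression of the form (8.1) satisfies $N\lesssim1$. We use induction on $n$.

Let $n=0$. For weight zero we put $H=M$. A positive weight is at least one, and then $M\lesssim\ell^{-1}$ by the definition of the norm.

Let $n\ge1$. All terms of (8.1) with $J\ne\emptyset$ are already defined. Denote their sum by $N'$. It suffices to prove

$$M-N'\lesssim\ell^{-1}\quad\text{on functions supported in }|x|\ge\ell/2. \tag{8.2}$$

Indeed, Lemma 5.4 with $k=0$ then produces a single term $H(\mathbf B)\prod_i\delta(x_i)$ if $s=0$, and no term if $s\ge1$. The distribution $H(\mathbf B)$ is determined by the resulting estimate. So it does not depend on the compact set chosen, and it is symmetric in the vertices. In proving (8.2) we may assume that $\ell$ is large.

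*Step 1: the outer group.* Take $x\in\mathbb R^{4n}\setminus\{0\}$. The set $\{0,x_1,\dots,x_n\}$ has at least two elements. So it contains a point $z\ne0$ whose time coordinate is minimal or maximal.

Consider the minimal case, and let $I=\{i:x_i=z\}$. No other point of the set, in particular not the origin, lies in the causal past of $z$. Moreover, $z$ is outside the closed future light cone.

Both facts persist in a neighborhood of $x$. We choose this neighborhood so that the points $x_i$, $i\in I$, remain in a ball $\mathcal O$ around $z$ which is disjoint from the closed future cone. We also take $\mathcal O$ so small that it meets at most one incoming line, for all $p$ in a neighborhood of our compact set.

By compactness and a partition of unity, we may assume that $F$ is supported in such a neighborhood, rescaled by $\ell$. The sources stay at bounded distance from the origin, so on the support of $F$

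$$T(\mathbf B)=T(\mathbf B\setminus I)\,T(\mathbf B_I).$$

The maximal case is the mirror image of this one. There $T(\mathbf B_I)$ stands on the left and acts on the outgoing particles, and creation and annihilation exchange their roles. We treat the minimal case only.

*Step 2: negligible terms.* The operator $T(\mathbf B_I)$ acts directly on the incoming massive particles. Consider first a monomial which annihilates two or more of them.

Let two of these have three-velocities $\vec v_1,\vec v_2$ and be annihilated at $x_i,x_j\in\ell\mathcal O$. The gradient of the phase $p_1\cdot x_i+p_2\cdot x_j$ in $(\vec p_1,\vec p_2)$ has size comparable to

$$|\vec x_i-x_i^0\vec v_1|+|\vec x_j-x_j^0\vec v_2| .$$

Since $|\vec v_1-\vec v_2|$ is bounded from below, this is at least $c'\ell$ once $\mathcal O$ is small enough. Integrate over the annihilated momenta first. Repeated integration by parts yields a test function which is negligible together with all its derivatives. By translation invariance, the created wave function is then negligible and rapidly decreasing. The kernels of $T(\mathbf B\setminus I)$ are polynomially bounded, so the whole term is negligible.

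The other monomials annihilate at most one particle, and Lemma 5.2(B) applies to them. Up to negligible terms, only the kernels $t_0$ and $t_1$ of the derivatives of $\mathbf B_I$ remain. The created massless particles have momenta at most $\ell^{\delta-1}$, and all of them are absorbed by $T(\mathbf B\setminus I)$. The new massive momenta $\tilde p$ lie in a slightly larger compact set of distinct velocities, to which we confine them by a smooth cutoff.

Therefore, up to a negligible term,

$$M(\mathbf B;F)=\sum M(\mathbf B';F'), \tag{8.3}$$

where the sum runs over the sets of contractions. Each $\mathbf B'$ is a derivative of $\mathbf B\setminus I$, and

$$F'=\int\prod_ad\mu(k_a)P_a(k_a)\Big[t_0(Fe_k)+\sum_j\int d\nu(p_j)\,t_1(Fe_k;\tilde p_j,p_j)\Big]. \tag{8.4}$$

The kernels act on the variables $x_i$, $i\in I$, and $t_1$ acts on the indices of the $j$-th particle. The momenta of the other particles are unchanged. Thus $F'$ is a function of $(p',\tilde p,y)$ and of the $x_i$ with $i\notin I$.

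*Step 3: replacement by Wilson lines.* Let $F''$ be given by (8.4) with the bracket replaced by $w^\gamma(Fe_k)$, where $\gamma$ is the star of $(p',\tilde p)$. At most one line meets $\ell\mathcal O$. So by W.2

$$w^\gamma=w^\emptyset+\sum_jw_1^{\gamma_j}$$

there, where $\gamma_j$ is the line through the origin in the direction $\tilde p_j$. We claim that, for every $K$,

$$\|F''\|_{K,\ell}\lesssim1,\qquad \|F'-F''\|_{K,\ell}\lesssim\ell^{-1}. \tag{8.5}$$

By (6.2) the contractions cost only a factor $\ell^{C\delta}$, and $\delta$ is at our disposal. The first bound then follows from W.3 and W.4. For the term with $t_0$, the second bound is (6.1).

For the $j$-th term, pass to the rest frame of $\tilde p_j$. Write $f(p_j)$ for $Fe_k$, regarded as a test function in the variables $x_i$, $i\in I$. By Lemma 5.2(B), only $|\vec p_j|\le\ell^{\delta-1}$ contributes. In this region replace $t_1$ by $\tau$, $d\nu(p_j)$ by $d^3p_j/(2\pi)^3$, and $f(p_j)$ by $f(\tilde p_j)$. By (5.1), (6.1) and the smoothness of $F$ in $p_j$, each replacement makes an error $O(\ell^{-1+\varepsilon+C\delta})$. Lifting the restriction on $\vec p_j$ leaves

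$$\int\frac{d^3p_j}{(2\pi)^3}\,\tau\big(f(\tilde p_j);-\vec p_j\big)=w_1^{\gamma_j}\big(f(\tilde p_j)\big).$$

This proves the bound on the supremum. Derivatives in all variables other than $\tilde p_j$ fall on $F$ and $e_k$, and are estimated in the same way.

For derivatives in $\tilde p_j$ we use covariance. The maps

$$f\mapsto\int d\nu(p_j)\,t_1\big(f(p_j);\tilde p_j,p_j\big),\qquad f\mapsto w_1^{\gamma_j}\big(f(\tilde p_j)\big)$$

both commute with the action of the Lorentz group. A Lorentz generator applied to the result is therefore transferred to $f$. There it acts on $p_j$, on the labels, and through operators $x\,\partial_x$. Since $|x|\le c\ell$, these cost one derivative in our norms and no power of $\ell$. Iterated generators control all derivatives on compact subsets of the mass shell. This proves (8.5).

*Step 4: conclusion.* The lists $\mathbf B'$ have fewer than $n$ vertices. The induction hypothesis, the bound $N\lesssim1$ and (8.5) give

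$$M(\mathbf B';F')-N(\mathbf B';F'')\lesssim\ell^{-1}.$$

It remains to identify the sum of the terms $N(\mathbf B';F'')$.

Since $F$ vanishes when $x_i=0$ for some $i\in I$, only sets $J\supset I$ contribute to $N'(\mathbf B;F)$. For these sets W.1 gives

$$T^\gamma(\mathbf B_J)=T^\gamma(\mathbf B_{J\setminus I})\,T^\gamma(\mathbf B_I).$$

The last factor acts on incoming lines only. Under $\triangleright$ its matrices therefore stand on the far right, exactly as those of $t_1$ do in (8.3). Wick's theorem expresses $N'(\mathbf B;F)$ as a sum over contractions between $I$ and $J\setminus I$.

Up to the negligible cutoff on the $k_a$, this is $\sum N(\mathbf B';F'')$. The latter sum also contains contractions ending on a source or on a vertex outside $J$. Those terms vanish, because $H$ is zero for positive weight. Together with (8.3), this proves (8.2). ∎

We now sum over the vertices. For $\Phi\in\mathcal D$, let $\Phi_\ell$ be its image under the unitary dilation which divides all momenta by $\ell$. Write $g_\ell(x)=g(x/\ell)$. The amplitude with soft massless states $\Phi,\Phi'$ is

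$$M_\ell(\Phi',\Phi)=\big(p',\Phi'_\ell\,\big|\,T\big(\mathbf O(y)\,e^{i\mathcal L(g_\ell)}\big)\,\big|\,p,\Phi_\ell\big).$$

Without sources it is a matrix element of the Bogoliubov operator $S(g_\ell)$.

**Theorem 8.2.** Suppose that Assumption 2.1, N.wAL and N.M hold. There is a formal power series $H$ of distributions in $(p',p)\in U$ and $y$ with the following property. For every Schwartz function $g$ with $g(0)=1$, all $\Phi,\Phi'\in\mathcal D$ and all $\varepsilon>0$,

$$M_\ell(\Phi',\Phi)=\big(\Phi'_\ell\,|\,S^\gamma(g_\ell)\Phi_\ell\big)\triangleright H+O(\ell^{-1+\varepsilon}). \tag{8.6}$$

This holds in each order in $e$, after smearing with any compactly supported test function. In each order the first factor is a polynomial in $\log\ell$ with coefficients smooth on $U$, and it does not depend on the sources. The series $H$ does not depend on $g$, $\Phi$ or $\Phi'$.

*Proof.* Let $H(l_1,\dots,l_n)$ be the distribution of Proposition 8.1 for the undifferentiated sources and the vertices $\mathcal L_{l_1},\dots,\mathcal L_{l_n}$. Put

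$$H=\sum_n\frac{i^n}{n!}\sum_{l_1,\dots,l_n}e^{l_1+\dots+l_n}H(l_1,\dots,l_n).$$

Expand $M_\ell(\Phi',\Phi)$ by (2.1). For a term of weight $s$, the matrix element of the massless Wick monomial between $\Phi'_\ell$ and $\Phi_\ell$ has the form $\ell^{-s}G(x/\ell,y/\ell)$, where $G$ has bounded derivatives of all orders. If $g$ has compact support, the resulting test functions have norms bounded uniformly in $\ell$, and Proposition 8.1 applies.

For a Schwartz function $g$, split the test function into dyadic pieces supported in $|x|\le2^{j+1}\ell$. Their norms at the scale $2^j\ell$ decrease rapidly in $2^j$, so the errors add up to $O(\ell^{-1+\varepsilon})$.

In (8.1), the vertices outside $J$ are undifferentiated and sit at the origin, where $g_\ell=1$. The sum over $n$ and $J$ therefore splits into the product in (8.6). The properties of the first factor follow from W.3 and W.4. ∎

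**Corollary 8.3.** Let $M_\ell=M_\ell(\Omega,\Omega)$, where $\Omega$ is the vacuum, and let $W_\ell$ be the linear map $X\mapsto(\Omega|S^\gamma(g_\ell)\Omega)\triangleright X$. Then the adiabatic limit

$$\lim_{\ell\to\infty}W_\ell^{-1}M_\ell=H$$

exists in every order and is independent of $g$. The amplitude $H$ is Poincaré covariant. In the absence of sources it conserves the total four-momentum.

*Proof.* We have $W_\ell=1+O(e)$. So each order of $W_\ell^{-1}$ is a polynomial in $\log\ell$ with smooth coefficients, and the limit follows from (8.6).

A Lorentz transformation of $W_\ell^{-1}M_\ell$ only changes $g$, which does not affect the limit. A translation by $a$ replaces $g_\ell$ by $g_\ell(\cdot-a)$. The norms of the difference of these two functions are $O(\ell^{-1})$. Since $M\lesssim1$ by Proposition 8.1, the limit is again unchanged. ∎

## 9 Application in Yang–Mills theory

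Consider a gauge theory with a compact simple group, any number of massless quarks, and massive quarks in irreducible representations. Each massive flavor is a multiplet, and its space $V$ consists of the spin and color states of the quark and the antiquark. The internal symmetries are the global color transformations, the flavor numbers and charge conjugation.

The vertex $\mathcal L$ is the sum of the three-gluon, ghost-gluon and quark-gluon terms. The four-gluon term can be listed as a second vertex or, as in [DHKS94], introduced as a normalization term of the second order product. Assumption 2.1 holds in both formulations.

By W.5, a line with velocity $v$ contributes the vertex $v^\mu A_\mu^at_a$, where $t_a$ are the color matrices of the particle. Causality orders these matrices along the line. So $S^\gamma(g)$ is a renormalized form of

$$T\Big[e^{i\mathcal L_0(g)}\prod_j \mathrm P\exp\Big(ie\int_{\gamma_j}g\,A^a_\mu t^{(j)}_a\,dx^\mu\Big)\Big],$$

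where $\mathcal L_0$ is the interaction of the gluons, ghosts and massless quarks. Theorem 8.2 states that these Wilson lines carry all the infrared divergences, in every order. Examples are quark-quark scattering, the production of any number of heavy pairs by an electroweak current, and transitions between heavy flavors.

**Spin symmetry.** Suppose that the time-ordered products are covariant under space inversion. Then $W_\ell$ does not act on the spins.

To see this, write $w_1=w^{(0)}+\vec w\cdot\vec\sigma$, with $\vec\sigma$ the Pauli matrices, and assume that $\vec w=0$ in lower orders. Then $\vec w$ is supported on $\Delta$, and by W.4 it is a marginal term, with $s+|\alpha|=1$. So it carries at most one vector index, which comes from a derivative or from a gluon. No axial vector can be formed covariantly from one such index, hence $\vec w=0$. The construction in Proposition 7.2 preserves this property.

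**Gauge invariance.** The proofs above do not use gauge invariance, but they respect it. In the formulation with a single vertex it is the identity [DHKS94, Dü96]

$$[Q,T(\mathcal L,\dots,\mathcal L)]=i\sum_j\partial^{x_j}_\mu\,T(\mathcal L,\dots,\mathcal K^\mu(x_j),\dots,\mathcal L). \tag{9.1}$$

Here $Q$ is the free BRST charge, which acts only on the massless fields and has dimension one. The polynomial $\mathcal K^\mu$ has dimension four and ghost number one.

The proof of Theorem 7.1 applies equally to lists with one label derived from $\mathcal K^\mu$. For such lists $\sigma=0$, by the conservation of ghost number. Both sides of (9.1) scale in the same way. Evaluating (9.1) on $f_\ell$ between dilated states, we find that it holds separately for the relevant terms of each degree and for the almost homogeneous parts. The mass term commutes with $Q$.

It follows that the subtractions of Step 4 preserve (9.1) in the order in which they are made. It also follows that, whenever the full theory satisfies (9.1), so do the products $T^\gamma$ of the empty configuration and of single lines. We do not reprove the absence of anomalies, for which see [Dü96, Ho08].

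**Lowest order.** Let $\chi_{ij}$ be the relative rapidity of two particles. Let $\mathbf t_j$ act by left multiplication with the color matrices for an outgoing particle, and by minus right multiplication for an incoming one. In order $e^2$, apart from the vacuum factor, $W_\ell$ is given by the exchange of one gluon. An elementary integration gives for the coefficient of $\log\ell$

$$\frac{e^2}{8\pi^2}\Big[\sum_{i,j}\mathbf t_i\cdot\mathbf t_j\ \chi_{ij}\coth\chi_{ij}-2\pi i{\sum_{i<j}}'\,\mathbf t_i\cdot\mathbf t_j\,\coth\chi_{ij}\Big].$$

The primed sum runs over pairs which are both incoming or both outgoing, and $\chi\coth\chi$ is read as $1$ for $\chi=0$. This is the known one-loop soft anomalous dimension [KR86, MSS09]. Its second term is the non-abelian Coulomb phase.

## 10 Summary and outlook

We have proved that, in every model satisfying Assumption 2.1 and the two normalization conditions, the infrared divergences of the amplitudes of massive particles are those of Wilson lines. This holds to all orders, and the normalization conditions can always be met. Removing the Wilson lines gives Poincaré covariant amplitudes which do not depend on the switching function. The class of models includes Yang–Mills theory with massive and massless quarks.

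The result has three limitations.

1. The massless external particles must have momenta of order $1/\ell$. Gluons of fixed momentum have collinear divergences, which require a different argument.
2. Coinciding velocities are excluded among the incoming and among the outgoing particles. The Coulomb phase is singular there already in the lowest order.
3. The amplitude $H$ is obtained as a distribution. We do not show that it can be squared, so the construction of inclusive cross sections from it remains open.

## References

[AC75] T. Appelquist, J. Carazzone, Phys. Rev. D 11 (1975) 2856.

[BF00] R. Brunetti, K. Fredenhagen, Commun. Math. Phys. 208 (2000) 623.

[BN09] T. Becher, M. Neubert, Phys. Rev. D 79 (2009) 125004.

[BS75] P. Blanchard, R. Seneor, Ann. Inst. H. Poincaré A 23 (1975) 147.

[DD23] P. Duch, W. Dybalski, *Infrared problem in quantum electrodynamics*, arXiv:2307.06114.

[DF04] M. Dütsch, K. Fredenhagen, Rev. Math. Phys. 16 (2004) 1291.

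[DHKS94] M. Dütsch, T. Hurth, F. Krahe, G. Scharf, Nuovo Cim. A 106 (1993) 1029; A 107 (1994) 375.

[Do64] J. D. Dollard, J. Math. Phys. 5 (1964) 729.

[Du17] P. Duch, *Massless fields and adiabatic limit in quantum field theory*, doctoral thesis, arXiv:1709.09907.

[Du18] P. Duch, Ann. Henri Poincaré 19 (2018) 875, arXiv:1801.10147.

[Du21] P. Duch, Rev. Math. Phys. 33 (2021) 2150032, arXiv:1906.00940.

[Dü96] M. Dütsch, Nuovo Cim. A 109 (1996) 1145.

[EG73] H. Epstein, V. Glaser, Ann. Inst. H. Poincaré A 19 (1973) 211.

[EG76] H. Epstein, V. Glaser, *Adiabatic limit in perturbation theory*, in: Renormalization Theory, Reidel (1976) 193.

[EH90] E. Eichten, B. Hill, Phys. Lett. B 234 (1990) 511.

[FS14] I. Feige, M. D. Schwartz, Phys. Rev. D 90 (2014) 105020.

[FS26] I. Frolov, A. Schwarz, *Infrared problem in quantum electrodynamics*, arXiv:2608.00204.

[Ge90] H. Georgi, Phys. Lett. B 240 (1990) 447.

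[Gr90] B. Grinstein, Nucl. Phys. B 339 (1990) 253.

[Ho08] S. Hollands, Rev. Math. Phys. 20 (2008) 1033.

[HS20] H. Hannesdottir, M. D. Schwartz, Phys. Rev. D 101 (2020) 105001.

[HW02] S. Hollands, R. M. Wald, Commun. Math. Phys. 231 (2002) 309.

[IW89] N. Isgur, M. B. Wise, Phys. Lett. B 232 (1989) 113.

[KF70] P. P. Kulish, L. D. Faddeev, Theor. Math. Phys. 4 (1970) 745.

[Ki95] C. Kim, Ann. Phys. 243 (1995) 117.

[KR86] G. P. Korchemsky, A. V. Radyushkin, Phys. Lett. B 171 (1986) 459.

[Kr98] A. S. Kronfeld, Phys. Rev. D 58 (1998) 051501.

[MSS09] A. Mitov, G. Sterman, I. Sung, Phys. Rev. D 79 (2009) 094015.

[Pi01] G. Pinter, Annalen Phys. 10 (2001) 333.

[PS16] G. Popineau, R. Stora, Nucl. Phys. B 912 (2016) 70.

[SY26] G. Sterman, Z. Yu, *Collinear factorization and evolution*, arXiv:2610.38666.

[We65] S. Weinberg, Phys. Rev. 140 (1965) B516.

[YFS61] D. R. Yennie, S. C. Frautschi, H. Suura, Ann. Phys. 13 (1961) 379.
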